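# Jiang–Su stability of simple Fell-bundle algebras over virtually nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a separable Fell bundle over a finitely generated virtually nilpotent group, whose unit fibre is unital and has finite nuclear dimension. We prove that if its C\*-algebra is simple and infinite-dimensional, then it is $\mathcal Z$-stable and has nuclear dimension at most one. The unit fibre need not be simple or commutative, and no Rokhlin, outerness or trace-space hypothesis is imposed. In particular, every simple twisted algebra of a row-finite $k$-graph without sources has nuclear dimension at most one and is stably finite or purely infinite.

## 1. Introduction

Raeburn [Ra] realises twisted higher-rank graph algebras as C\*-algebras of deformed Fell bundles and gives criteria for their simplicity. We ask whether simple algebras of this kind have the regularity required by the classification theorem. It suffices to control the unit fibre, which deformation leaves unchanged.

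**Theorem A.** *Let $G$ be a finitely generated virtually nilpotent group. Let $(B_g)_{g\in G}$ be a Fell bundle with separable fibres, whose unit fibre has finite nuclear dimension and contains a nonzero projection. If the C\*-algebra $B$ of the bundle is simple, then $B$ is elementary or $\mathcal Z$-stable. In particular, $\dim_{\rm nuc}B\le1$.*

The dimension hypothesis cannot be dropped, even for minimal homeomorphisms [GK].

**Corollary B.** *Let $A$ be separable and unital with finite nuclear dimension, and let $G$ be as above. Each of the following has nuclear dimension at most one whenever it is simple:*

1. *the crossed product of $A$ by any action of $G$, possibly twisted or partial;*
2. *a separable C\*-algebra carrying an action of a compact abelian Lie group with fixed-point algebra $A$;*
3. *the Cuntz–Pimsner algebra of a finitely generated projective correspondence over $A$ with unital injective left action.*

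**Corollary C.** *Let $\Lambda$ be a row-finite $k$-graph without sources, and let $c$ be a $\mathbb T$-valued 2-cocycle on $\Lambda$ such that $C^*(\Lambda,c)$ is simple.*

1. *$C^*(\Lambda,c)$ is elementary or $\mathcal Z$-stable, and has nuclear dimension at most one.*
2. *It is stably finite if $\Lambda$ has a faithful graph trace, and is a UCT Kirchberg algebra otherwise.*
3. *In the second case, the simple deformations of $C^*(\Lambda)$ by cocycles on $\mathbb Z^k$ are all isomorphic to one another.*

### Previous results

Theorem A was known under three kinds of additional hypotheses.

*Commutative unit fibre.* Following Toms–Winter [TW], Szabó [Sz] and Szabó–Wu–Zacharias [SWZ], Hirshberg and Wu [HW] proved finite nuclear dimension for actions of these groups on finite-dimensional spaces, without assuming simplicity. See [Ge] for partial actions and [GL] for free actions of general amenable groups.

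*Simple unit fibre.* After a long series of results with restrictions on traces, the preprints [O1] and [Ga] prove that crossed products of simple, separable, unital, nuclear, $\mathcal Z$-stable algebras by amenable groups are $\mathcal Z$-stable.

*Rokhlin conditions.* For general coefficient algebras, the results I know require finite Rokhlin dimension [HWZ, SWZ, BTZ], or a weak Rokhlin property together with comparison hypotheses [ELNW].

The new content of Theorem A is the removal of all these hypotheses.

For $k$-graphs, an Huef and Williams [aHW] record that finite nuclear dimension was unknown even for simple 2-graph algebras. Recent results treat 1-graphs [EFS] and purely infinite $k$-graph algebras [Pa]. The dichotomy in Corollary C(2) was known in the unital case [PSS]; see also [CaHS]. A recent preprint of Elek and Timár [ET] concerns the almost finite/purely infinite dichotomy for minimal amenable ample groupoids, which include the groupoids of cofinal $k$-graphs. I have not compared it in detail with Corollary C and claim no priority for the cases it covers. Theorem A assumes neither a groupoid model nor zero-dimensionality.

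### Method

Sections 3–6 show that elements of the unit fibre with small trace are small in the Cuntz semigroup of $B$. They use excision [AAP], general position in the spirit of [Li, Sz], and a greedy matching argument inspired by [Na].

Section 7 constructs a central, uniformly distributed element in a tracial ultrapower of the unit fibre. Gaussian methods for equivariant property Γ appear in [O1, Ga], and the passage from tracial real rank zero to property Γ appears in [O2]. Our unit fibre need not contain approximately central matrices, so we use a martingale construction.

Section 8 finds approximately central matrices for one trace at a time. Section 9 glues them, in the manner of [CETWW]. No 2026 preprint is used in the proofs.

## 2. Preliminaries

Fix a word metric on $G$, with balls $S_\rho$, and an integer $\gamma\ge1$ such that $|S_\rho|=O(\rho^\gamma)$. All subgroups of $G$ are finitely generated, so there are countably many.

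Fix a free ultrafilter $\omega$. We write $E_\omega$ for the norm ultrapower, and "most $i$" refers to $\omega$. Order zero maps are completely positive contractions. They lift from quotients and are stable under small perturbations, because cones over finite-dimensional algebras are projective.

For self-adjoint $a\in E$, put
$$\ker a=1_{\{0\}}(a)\in E^{**},\qquad f_\kappa(a)=(1-|a|/\kappa)_+ .$$
"Generic" means "for all elements of a dense $G_\delta$ subset of $E_{sa}$". The tracial state space is $T(E)$, and $d_\nu(a)=\lim_j\nu(a^{1/j})$. Bauer's maximum principle and compactness give the following.

**(D)** Let $\varphi_t$ be a decreasing sequence of upper semicontinuous affine functions on a compact convex set. If $\lim_t\varphi_t<0$ at every extreme point, then some $\varphi_t$ is negative everywhere.

### Quoted results

**(Q1)** [WZ] Nuclear dimension does not increase under quotients, hereditary subalgebras, stabilisation or inductive limits, and its finiteness passes to extensions. For a separable homogeneous algebra it is the dimension of the spectrum. If $E$ is separable and $\dim_{\rm nuc}E\le l$, there are completely positive contractions
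$$E\xrightarrow{\psi_i^j}F_i^j\xrightarrow{\phi_i^j}E\qquad(0\le j\le l,\ i\in\mathbb N)$$
with $F_i^j$ finite-dimensional, $\phi_i^j$ order zero, $(\psi_i^j)_i$ asymptotically order zero, and $\sum_j\phi_i^j\psi_i^j\to\mathrm{id}$ pointwise.

**(Q2)** [Ro] Write $x<_sy$ if $(n+1)x\le ny$ for some $n\ge1$. If $\dim_{\rm nuc}E\le l$ and $x<_sy_j$ in $\mathrm{Cu}(E)$ for $0\le j\le l$, then $x\le\sum_jy_j$.

**(Q3)** [OPR, Proposition 2.1] Let $u$ be an order unit of a positively preordered commutative monoid. If $f(x)<f(u)$ for every state $f$, possibly vacuously, then $x<_su$.

On a unital nuclear algebra, lower semicontinuous dimension functions come from traces [BH, Ha]. Thus each normalised dimension function $f$ satisfies $f((a-\varepsilon)_+)\le d_\nu(a)\le f(a)$, for all $a\ge0$ and $\varepsilon>0$, for some tracial state $\nu$.

**(Q4)** [BP, AP] Real rank zero passes to hereditary subalgebras, quotients, matrix algebras and inductive limits. It implies that the Murray–von Neumann monoid $V(E)$ has refinement.

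**(Q5)** [EGM] The C\*-algebra of a finitely generated virtually nilpotent group has finite nuclear dimension.

**(Q6)** [CETW, Theorem 4.6], [KR] Let $E$ be separable, unital and nuclear, with $T(E)\ne\emptyset$, no finite-dimensional quotients, and uniform property Γ. For every $n$ there are approximately central order zero maps $\psi:M_n\to E$ with $\sup_\nu\nu(1-\psi(1))$ arbitrarily small.

**(Q7)** [SW] Let $M\cong M\bar\otimes\mathcal R$ have separable predual. Every action $\alpha$ of a countable amenable group on $M$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal R}$. Hence there are unital homomorphisms $M_n\to M$ that are asymptotically central and asymptotically invariant in the strong-\* topology.

**(Q8)** Let $E$ be simple, separable, unital, nuclear and infinite-dimensional. Then $\mathcal Z$-stability, finite nuclear dimension and $\dim_{\rm nuc}E\le1$ are equivalent [Wi, CETWW]. They hold if, for every $n$ and every nonzero $b\in E_+$, there are approximately central order zero maps $\phi:M_n\to E$ with $1-\phi(1)\precsim b$ [HO, Theorem 4.1].

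### Gradings

A *grading* of a C\*-algebra $C$ consists of closed subspaces $C_g$ with dense span, such that $C_gC_h\subset C_{gh}$ and $C_g^*=C_{g^{-1}}$, and a conditional expectation $\mathbb E:C\to C_e$ that kills the other $C_g$.

Since $G$ is amenable, $C$ is the C\*-algebra of the bundle $(C_g)$, the map $\mathbb E$ is faithful, and $C$ is nuclear when $C_e$ is [Ex]. Consequently, the kernel of a graded surjection is generated by its degree-$e$ part. It therefore has a quasicentral approximate unit of degree $e$.

Let $B$ be separable and graded, with $A=B_e$ unital and $m=\dim_{\rm nuc}A<\infty$. Define
$$D=\overline{\rm span}\{b\otimes e_{g,h}:b\in B_{gh^{-1}}\}\subset B\otimes\mathcal K(\ell^2G).$$
The right regular representation $u$ gives an action $\alpha_g=\operatorname{Ad}u_g$ on $D$, and $\sum_gDu_g$ is dense in $B\otimes\mathcal K$.

For finite $F\subset G$ containing $e$, put
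$$p_F=\sum_{g\in F}1\otimes e_{g,g},\qquad D_F=p_FDp_F,$$
and let $I_F$ be the ideal of $D$ generated by $p_F$. We write $p_e=p_{\{e\}}$ and identify $A=p_eDp_e$ and $B_g=p_eDu_gp_e$. The ideal $I_F$ is a finite sum of ideals Morita equivalent to $A$. Hence $m_F:=\dim_{\rm nuc}I_F$ is finite, and $m_{\{e\}}=m$.

For $x,y\in\mathrm{Cu}(D)$, write $x\le_By$ if this inequality holds in $\mathrm{Cu}(B)$. Translation by $\alpha_g$ does not change classes in $\mathrm{Cu}(B)$. We need two elementary observations.

* If $b\in A_+$ is full in $B$, then applying $\mathbb E$ shows that $\sum_ix_i^*bx_i$ is invertible for some finite family of homogeneous $x_i$. So each $[p_F]$ lies below a finite sum of translates of $[b]$ in $\mathrm{Cu}(D)$.
* Each $\tau\in T(B)$ gives an invariant trace $\tau\otimes\mathrm{Tr}$ on $\bigcup_FD_F$, also denoted $\tau$. Conversely, an invariant trace $\nu$ with $\nu(p_e)=1$ satisfies $\nu(x^*x)=\nu(xx^*)$ for homogeneous $x\in B$. Thus $\nu\circ\mathbb E\in T(B)$.

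Except in Lemma 5.1 and Section 7, **$B$ is assumed simple**.

## 3. Positive elements dominate elements of the unit fibre

**Lemma 3.1.** *If $A$ is finite-dimensional, then $B$ has finite nuclear dimension. Otherwise every nonzero $b\in B_+$ Cuntz-dominates a nonzero element of $A_+$.*

*Proof.* Let $q\in A^{**}\subset B^{**}$ be a minimal projection of $A^{**}$. By separability there is a positive contraction $a\in A$ with $a^i\downarrow q$.

For $x,y\in B_g$ we have $qx^*A^{**}yq\subset\mathbb Cq$. Hence $\mathcal H_g=\overline{B_gq}$ is a Hilbert space, on which the strong and norm topologies agree. For $x\in B_g$ and $y\in B_h$, it follows that $xqyq=\lim_ixa^iyq\in\mathcal H_{gh}$. Therefore $T=\overline{qBq}$ is a C\*-algebra with unit $q$, and $\mathcal E=\overline{Bq}$ is a countably generated Hilbert $T$-module.

Each $qB_gq$ is zero or is spanned by a unitary $t_g\in T$. The indices of the nonzero spaces form a subgroup $H$, and $t_gt_h\in\mathbb Tt_{gh}$. The $t_h$ corresponding to a finite generating set of $H$ generate a central extension of a quotient of $H$. This group is virtually nilpotent, so $l:=\dim_{\rm nuc}T<\infty$ by (Q5). If $A$ is finite-dimensional, $T$ is a full corner of $B$, which proves the first assertion.

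Suppose that $A$ is infinite-dimensional. We have $\mathcal H_gt_h=\mathcal H_{gh}$ for $h\in H$, and $\mathcal H_g\perp\mathcal H_{g'}$ unless $gH=g'H$. The algebra $A$ preserves each $\mathcal H_g$ and, by simplicity of $B$, acts faithfully on $\mathcal E$. So the sum of the $\mathcal H_g$ over coset representatives is infinite-dimensional. In the Hilbert-module picture of $\mathrm{Cu}(T)$ [CEI], this gives $N[T]\le[\mathcal E]$ for all $N$.

Choose orthogonal nonzero positive elements $b_0,\dots,b_l\in\overline{bBb}$. If $1=\sum_{i=1}^Kx_i^*b_jx_i$, then $\xi\mapsto(b_j^{1/2}x_i\xi)_i$ embeds $\mathcal E$ in $(\overline{b_j\mathcal E})^K$. Thus $[T]<_s[\overline{b_j\mathcal E}]$, and (Q2) gives $[T]\le[\overline{b\mathcal E}]$. As $T$ is unital, some $\xi\in\overline{b\mathcal E}$ satisfies $\xi^*\xi=q$. Hence there is $x\in B$ such that $y=x^*bx-1$ satisfies $\|qyq\|<1/2$.

For any states $\sigma_i$, each cluster point of the functionals $\sigma_i(a^i\,\cdot\,a^i)$ vanishes on $1-a$, so is supported on $q$. Therefore $\limsup_i\|a^iya^i\|\le\|qyq\|$. For large $i$ we obtain $0\ne(a^{2i}-\frac12)_+\precsim b$. ∎

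From now on, when $B$ is simple we assume that $A$ is infinite-dimensional. Glimm's halving lemma and Lemma 3.1 give:

**(S)** For every nonzero $b\in B_+$ and every $K\in\mathbb N$, there is a nonzero $b'\in A_+$ with $K[b']\le[b]$ in $\mathrm{Cu}(B)$.

## 4. A rounding lemma

**Lemma 4.1.** *Let $I$ be an ideal of $D$ with $\dim_{\rm nuc}I\le l$. Let $x,y\in\mathrm{Cu}(I)$ and $z\in\mathrm{Cu}(D)$, and let $S\subset G$ have finite cardinality $s\ge1$. If*
$$4s^2n\,x\le n\sum_{g\in S}\alpha_g(y)+s^2n\,z$$
*for some $n\ge1$, then $x\le_B(l+1)^2(y+z)$.*

*Proof.* We first prove a splitting statement. Suppose that $(\sum_\lambda n_\lambda)x\le\sum_\lambda z_\lambda$, with finitely many terms, and that $x'\ll x$. Then there are $x_{\lambda j}\in\mathrm{Cu}(I)$, $0\le j\le l$, with
$$x'\le\sum_{\lambda,j}x_{\lambda j},\qquad n_\lambda x_{\lambda j}\le z_\lambda .\tag{4.1}$$

The map $[X]\mapsto[\overline{XI}]$ on Hilbert modules is additive and order preserving, does not increase classes, and fixes $\mathrm{Cu}(I)$. So we may assume $x=[a]$ and $z_\lambda=[c_\lambda]$, with positive contractions $a,c_\lambda\in I\otimes\mathcal K$.

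Apply (Q1) to $I\otimes\mathcal K$. The induced maps $\psi^j,\phi^j$ into and out of $\prod_\omega F_i^j$ are order zero, so they preserve Cuntz inequalities. Given $\varepsilon>0$, there is thus $\delta>0$ such that, for most $i$,
$$\Big(\sum_\lambda n_\lambda\Big)[(\psi_i^j(a)-\varepsilon)_+]\le\sum_\lambda[(\psi_i^j(c_\lambda)-\delta)_+].$$
In each matrix block of $F_i^j$, some $\lambda$ therefore satisfies
$$n_\lambda\operatorname{rank}(\psi_i^j(a)-\varepsilon)_+\le\operatorname{rank}(\psi_i^j(c_\lambda)-\delta)_+ .$$
Assign each block to such a $\lambda$. This decomposes $(\psi^j(a)-\varepsilon)_+$ as an orthogonal sum $\sum_\lambda a_{\lambda j}$. We have $n_\lambda[a_{\lambda j}]\le[\psi^j(c_\lambda)]$ in the ultraproduct, since the implementing elements can be bounded by $\delta^{-1/2}$. Hence
$$n_\lambda[\phi^j(a_{\lambda j})]\le[\phi^j\psi^j(c_\lambda)]\le[c_\lambda],\qquad\Big\|a-\sum_{\lambda,j}\phi^j(a_{\lambda j})\Big\|\le(l+1)\varepsilon .$$
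For small $\varepsilon$, a suitable coordinate of the elements $(\phi^j(a_{\lambda j})-\varepsilon)_+$ gives (4.1).

To prove the lemma, we may likewise assume $z\in\mathrm{Cu}(I)$. Apply (4.1) with weight $2sn$ for each $n\alpha_g(y)$ and weight $2s^2n$ for $s^2nz$. Call the resulting pieces $x_{gj}$ and $x_{0j}$. Then
$$2sn\sum_g\alpha_g^{-1}(x_{gj})\le sn\,y,\qquad 2s^2n\,x_{0j}\le s^2n\,z .$$
By (Q2) in $I$, we have $\sum_g\alpha_g^{-1}(x_{gj})\le(l+1)y$ and $x_{0j}\le(l+1)z$. Sum over $j$ and take the supremum over $x'$. ∎

**Corollary 4.2.** *Let $F_0\subset F$ and $0\ne b\in A_+$. There is $\eta>0$ with the following property. If $w,z\in M_\infty(D_F)_+$, $[w]\in\mathrm{Cu}(I_{F_0})$, and $d_\nu(w)\le d_\nu(z)+\eta$ for all $\nu\in T(D_F)$, then*
$$[w]\le_B(m_{F_0}+1)^2([b]+8[z]).$$

*Proof.* Choose $S$ and $L$ with $[p_F]\le L\sum_{g\in S}\alpha_g[b]$. Put $s=|S|$ and $\eta=1/(8s^2L)$. By (Q3),
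$$4s^2L[(w-\varepsilon)_+]<_s[p_F]+8s^2L[z]$$
for every $\varepsilon>0$. Now apply Lemma 4.1. ∎

## 5. Real rank zero modulo negligible elements

We show that a generic self-adjoint element of $D_F$ has a very small kernel. The first lemma handles representations of large dimension.

**Lemma 5.1.** *Let $E$ be separable and unital with $\dim_{\rm nuc}E\le l$, and put $L=4(l+1)$. Let $d\ge1$, and let $y\in E_+$ satisfy $\pi(y)\ge1$ for every irreducible representation $\pi$ of dimension at most $d$. Then*
$$\{a\in E_{sa}:\nu(\ker a)<2\nu(y)+3L/d\text{ for all }\nu\in T(E)\}$$
*is open and dense.*

*Proof.* For $w\in E_+$, let $U(w)$ be the set of $a$ with $\nu(\ker a)<\nu(w)$ for all $\nu$. If $a\in U(w)$, then (D) gives $\nu(1_{[-\kappa,\kappa]}(a))<\nu(w)$ for all $\nu$ once $\kappa$ is small. The resulting inequalities $\nu(f_\kappa(a))<\nu(w)$ persist under small perturbations of $a$, so $U(w)$ is open.

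Put $R=2L(l+1)$ and
$$w'=\frac{(R+\frac12)w+y+L/d}{R+1}.$$
We show that $U(w)\subset\overline{U(w')}$. This suffices, because $U(2)=E_{sa}$ and the iterates of $w\mapsto w'$ converge in norm to $2y+2L/d$.

Let $a\in U(w)$ and $\varepsilon>0$. Choose $\kappa\le\varepsilon/(8L)$ as above. Put $f=f_\kappa(a)$ and $C=\overline{fEf}$, and let $q$ be the support projection of $f$. Let $C_0$ be the intersection of the kernels of the irreducible representations of $C$ of dimension less than $L$. Let $(c_t)$ be an increasing approximate unit of $C_0$.

If $\nu$ is extreme, then $\nu(f(1-c_t))\to0$ unless $\pi_\nu(E)''$ is a matrix algebra $M_k$ in which $q$ has rank less than $L$. In that case the limit is at most $\min(1,L/k)<\nu(y)+L/d$. By (D), some $c=c_t$ satisfies
$$\nu(f)<\nu(c)+\nu(y)+L/d\qquad(\nu\in T(E)).$$

Apply (Q1) to $C_0$. The components of $\psi_i^j(c)$ in blocks of size less than $L$ tend uniformly to zero. Otherwise a limit would give a nonzero order zero map from $C_0$ into such a block, and hence a nonzero representation of $C_0$ of dimension less than $L$.

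Discard these blocks. Let $p^j$ have rank $\lfloor k/L\rfloor$ in each remaining block $M_k$ of $F_i^j$, and put $x=\sum_j\phi_i^j(p^j)\in C$. For large $i$ and all $\nu$,
$$\|x\|\le l+1,\qquad d_\nu(x)\le\tfrac14\nu(q),\qquad\nu(\ker a)<2L\nu(x)+\nu(y)+L/d .$$

Let $q'=\ker(a+\varepsilon x)$. Since $x=qxq$ and $|a|\ge\kappa$ on $1-q$, we have $q'\le q$. Since $q'\wedge\ker x\le\ker a$,
$$\nu(q')\le\nu(\ker a)+\tfrac14\nu(q).$$
Finally, $q'xq'=-\varepsilon^{-1}q'aq'\le q'/(8L)$, so
$$2L\nu(x)\le\tfrac14\nu(q)+R\,\nu(q-q').$$
These inequalities give $(R+1)\nu(q')<(R+\frac12)\nu(q)+\nu(y)+L/d$. Hence $a+\varepsilon x\in U(w')$. ∎

Now fix $F$, and put $E=D_F$ and $l=m_F$. Regard $\operatorname{Prim}E$ as an open subset of the $G$-space $\operatorname{Prim}D$. Let $X_d$ be the locally closed set of $d$-dimensional irreducible representations of $E$. It is locally compact and metrisable, and has dimension at most $l$ by (Q1). A compact set $Y\subset X_d$ is closed in $\operatorname{Prim}E$, and the corresponding quotient $E|_Y$ is homogeneous with centre $C(Y)$.

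Call a subset of $X_d$ *thin* if it meets each $G$-orbit in at most $l$ points.

**Lemma 5.2.** *For generic $a\in E_{sa}$, each set $\{\pi\in X_d:\pi(a)\text{ is singular}\}$ is thin.*

*Proof.* Fix $d$ and $g_0=e,g_1,\dots,g_l\in G$. The set of $\pi$ for which the $g_j\pi$ are distinct points of $X_d$ is locally closed in $X_d$. It is a countable union of compact sets $K$ whose translates $g_jK$ are disjoint. By Baire's theorem, it suffices to show that the following open condition on $a$ is dense: for every $\pi\in K$, some $(g_j\pi)(a)$ is invertible.

Given $a$ and $\varepsilon>0$, cover $K$ by open sets on each of which a single constant $t\in(-\varepsilon,\varepsilon)$ makes all the $(g_j\pi)(a)+t$ invertible. Refine this to a finite closed cover consisting of $l+1$ disjoint families. Choose continuous $t_j:K\to[-\varepsilon,\varepsilon]$ equal to an appropriate constant on each member of the $j$th family.

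Transport $t_j$ to $g_jK$. Together these functions form a central element of $E|_{\bigcup_jg_jK}$. Adding to $a$ a self-adjoint lift of norm at most $\varepsilon$ gives the condition. ∎

**Lemma 5.3.** *Let $Y\subset X_d$ be compact and thin, and let $0\ne b\in A_+$. There is $w\in E_+$, invertible at every point of $Y$, with $[w]\le_B[b]$.*

*Proof.* By (S), it suffices to obtain $[w]\le_BC[b]$ with $C$ independent of $b$.

The translates of $b$ generate $D$ as an ideal. So we can cover $Y$ by finitely many compact subsets $Y_i$, with multiplicity at most $l+1$, and choose $g_i$ such that $\pi(\alpha_{g_i}^{-1}(b))\ne0$ for $\pi\in Y_i$. Let $z_i\in E^{**}$ be the central projection corresponding to $E|_{Y_i}$.

Choose a positive contraction $c_i\in E$ that lies in the ideal generated by $\alpha_{g_i}^{-1}(b)$ and equals $1$ on $Y_i$. Let $s_i$ be a strictly positive contraction in the kernel of $E\to E|_{Y_i}$. Then $a_i=c_i^{1/2}(1-s_i)c_i^{1/2}$ satisfies $1_{\{1\}}(a_i)=z_i$.

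Choose $F'$ such that $D_{F'}$ contains all the $\alpha_{g_i}(E)$. We claim that every extreme $\nu\in T(D_{F'})$ satisfies
$$\sum_i\nu(\alpha_{g_i}(z_i))\le l(l+1)d\cdot d_\nu(b).$$
If the left side is nonzero, the finite factor $\pi_\nu(D_{F'})''$ has a corner $M_d$. So $\nu$ is the normalised trace of an irreducible representation $\sigma$ of some finite dimension $k$. Extend $\sigma$ to $D$. The $i$th summand is $d/k$ if $\sigma\circ\alpha_{g_i}\in Y_i$, and is zero otherwise. Thinness allows at most $l(l+1)$ nonzero summands. Also $\sigma(b)\ne0$, so $d_\nu(b)\ge1/k$. This proves the claim.

Take $\eta$ from Corollary 4.2 for $\{e\}\subset F'$ and $b$. By (D), for some $t<1$ and all $\nu$,
$$\sum_id_\nu\big(\alpha_{g_i}((a_i-t)_+)\big)\le\sum_i\nu\big(1_{[t,1]}(\alpha_{g_i}(a_i))\big)<l(l+1)d\cdot d_\nu(b)+\eta .$$
The elements $\alpha_{g_i}(a_i)$ lie in $I_{\{e\}}$. By Corollary 4.2, $w=\sum_i(a_i-t)_+$ works with $C=(m+1)^2(1+8l(l+1)d)$. ∎

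**Proposition 5.4.** *For generic $a\in E_{sa}$ and every nonzero $b\in A_+$, there is $\kappa>0$ with $[f_\kappa(a)]\le_B[b]$.*

*Proof.* Let $J_d$ be the intersection of the kernels of the irreducible representations of $E$ of dimension at most $d$. Apply Lemma 5.1 with $1-y$ running through a countable approximate unit of $J_d$. For generic $a$, we obtain $\nu(\ker a)\le3L/d$ for all $d$ and all extreme $\nu$ not vanishing on $J_d$. Let $a$ also satisfy Lemma 5.2.

By (S), choose nonzero $b_0\in A_+$ with $((l+1)^2+1)[b_0]\le_B[b]$. Take $\eta$ from Corollary 4.2 for $F_0=F$ and $b_0$, and choose $d$ with $3L/d<\eta$. Choose nonzero $b_1\in A_+$ with $d[b_1]\le_B[b_0]$.

We construct $w_1,\dots,w_d\in E_+$, with $[w_k]\le_B[b_1]$, such that $c_k=a^2+w_1+\dots+w_k$ is invertible modulo $J_k$. Start with $c_0=a^2$ and $J_0=E$. Given $c_{k-1}$, we have $f_\kappa(c_{k-1})\in J_{k-1}$ for small $\kappa$. Hence the set of $\pi\in X_k$ at which $c_{k-1}$ is singular is compact. It is thin because $a$ is singular there. Lemma 5.3 supplies $w_k$.

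Now $\ker c_d\le\ker a$, and $\ker c_d$ vanishes modulo $J_d$. So $\nu(\ker c_d)<\eta$ for all extreme $\nu$. By (D) and Corollary 4.2, $[f_\kappa(c_d)]\le_B(l+1)^2[b_0]$ for small $\kappa$.

Thus $w=\sum_kw_k+f_\kappa(c_d)$ satisfies $[w]\le_B[b]$, and $a^2+w\ge\theta$ for some $\theta>0$. If $\kappa'^2<\theta$, compression by $f_{\kappa'}(a)$ gives $f_{\kappa'}(a)\precsim w$. ∎

Put $\mathcal D=\overline{\bigcup_F(D_F)_\omega}\subset D_\omega$. Call $(x_i)\in\mathcal D$ *negligible* if, for every $\varepsilon>0$ and every nonzero $b\in A_+$, we have $[(x_i^*x_i-\varepsilon)_+]\le_B[b]$ for most $i$. By (S) and the usual Cuntz inequalities for sums and products, the negligible elements form a closed invariant ideal $\mathcal N$.

**Corollary 5.5.** *$\mathcal D/\mathcal N$ has real rank zero.*

*Proof.* By separability, simplicity and (S), there is a sequence of nonzero $b_i\in A_+$ that is eventually Cuntz-below any given nonzero element of $B_+$. By Proposition 5.4, every self-adjoint element of $(D_F)_\omega$ has a representative $(a_i)$ with $[f_{\kappa_i}(a_i)]\le_B[b_i]$ for suitable $\kappa_i>0$.

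Put $s_i=\operatorname{sgn}(a_i)(1-f_{\kappa_i}(a_i))\in D_F$. Then $(1-s_i^2)$ is negligible and $(a_i+\varepsilon s_i)^2\ge\varepsilon^2s_i^2$. So $(a_i+\varepsilon s_i)$ is invertible in the image of $(D_F)_\omega$. These images therefore have real rank zero, and their union is dense. ∎

## 6. Comparison

Let $G$ act by $\alpha$ on a refinement monoid $V$, equipped with its algebraic preorder. Write $x\preceq x'$ if there is a finite decomposition $x=\sum_gz_g$ with $\sum_g\alpha_gz_g\le x'$. By refinement, this is a preorder compatible with addition. Put
$$\Sigma_\rho x=\sum_{g\in S_\rho}\alpha_gx,\qquad K=2\cdot10^\gamma .$$

The next result matches $y$ into $y'$ up to a remainder to which Lemma 4.1 will apply.

**Proposition 6.1.** *Suppose that $nKy\preceq ny'$ for some $n\ge1$. Then $y=y_1+r$, where $y_1\preceq y'$ and*
$$4|S_\rho|^2n'r\le n'\Sigma_\rho y'$$
*for some $\rho,n'\ge1$.*

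*Proof.* Passing to an invariant refinement submonoid containing the witnesses, we may assume that $V$ is countable. Write $x\le_*x'$ if $Nx\le Nx'$ for some $N\ge1$.

Choose $\rho_0\ge1$ such that the translations in the hypothesis lie in $S_{\rho_0}$. Put $\rho_j=3^j\rho_0$ and $u_j=\Sigma_{\rho_j}y'$. The hypothesis and its translates give
$$y\le_*u_0,\qquad K\Sigma_{2\rho_j}y\le_*u_{j+1}.\tag{6.1}$$

A *$j$-matching* is a pair of decompositions
$$y=r+\sum_{g\in S_{\rho_j}}z_g,\qquad y'=c+\sum_{g\in S_{\rho_j}}\alpha_gz_g .$$
We prove by induction that there is a $j$-matching with $(K/2)^jr\le_*u_j$. This suffices because $|S_{\rho_j}|^2=O(9^{\gamma j})$. The empty matching works for $j=0$.

*The greedy procedure.* Starting from the given $j$-matching, we build a sequence of $j$-matchings with remainders $r_t,c_t$. Each move transfers some $z'$, with $z'\le r_t$ and $\alpha_gz'\le c_t$, into $z_g$.

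A *task* is a triple $(s,g,z)$ with $g\in S_{\rho_j}$, $z\le r_s$ and $\alpha_gz\le c_s$. To execute it at time $t\ge s$, write $r_s=r_t+d$ and $c_s=c_t+d'$. Refinement gives $z'$ with
$$z'\le r_t,\qquad\alpha_gz'\le c_t,\qquad z\le z'+d+\alpha_g^{-1}d' .$$
Transfer this $z'$. There are countably many tasks, so we can arrange to execute each of them.

Let $\nu$ be an extreme state, normalised at $u_{j+1}$, on the order ideal generated by $u_{j+1}$. By (6.1), all the elements evaluated below lie in this ideal.

*Claim.* If $\lim_t\nu(r_t)>0$, then $\lim_t\nu(\alpha_g^{-1}c_t)=0$ for every $g\in S_{\rho_j}$.

Define
$$\nu'(x)=\lim_N\lim_t\ \sup\{\nu(z):z\le x,\ z\le Nr_t\}.$$
Refinement makes $\nu'$ subadditive, and replacing $N$ by $2N$ shows that it is superadditive. As $\nu'\le\nu$, extremality gives $\nu'=\lambda\nu$ for some $\lambda\in[0,1]$. Since $\nu'(r_s)\ge\lim_t\nu(r_t)>0$ for every $s$, we have $\lambda=1$.

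Put $x_t=\alpha_g^{-1}c_t$, and suppose that $\lim_t\nu(x_t)=2\theta>0$. There is $N$ such that, for every $s$, some $z$ satisfies $z\le x_0$, $z\le Nr_s$ and $\nu(z)>\nu(x_0)-\theta$. By refinement, a part of $z$ of value greater than $\theta$ lies below $x_s$. Splitting this part into $N$ pieces below $r_s$ gives a task $(s,g,z'')$ with $\nu(z'')>\theta/N$. Its execution shows that
$$\theta/N<\big(\nu(r_s)-\lim_t\nu(r_t)\big)+\big(\nu(x_s)-\lim_t\nu(x_t)\big).$$
This is false for large $s$, proving the claim.

If $\lim_t\nu(r_t)>0$, the claim and (6.1) give
$$\nu(u_j)\le\lim_t\nu(\Sigma_{\rho_j}c_t)+\nu(\Sigma_{2\rho_j}y)\le1/K .$$
By the induction hypothesis, $(K/2)^{j+1}\lim_t\nu(r_t)\le1/2$. This last inequality also holds when the limit is zero. By (D) and (Q3), $(K/2)^{j+1}r_t\le_*u_{j+1}$ for some $t$. ∎

**Theorem 6.2.** *For every nonzero $b\in B_+$ there is $\delta>0$ such that, for $a\in M_\infty(A)_+$,*
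$$d_\tau(a)<\delta\text{ for all }\tau\in T(B)\quad\Longrightarrow\quad a\precsim b\text{ in }B.$$
*In particular, $B$ is purely infinite if $T(B)=\emptyset$.*

*Proof.* Choose $b_1\in A_+$ of norm one with $(2(m+1)^2+3)[b_1]\le[b]$ in $\mathrm{Cu}(B)$. Choose $\delta>0$ with $K\delta\le d_\tau((b_1-\frac12)_+)$ for all $\tau$. Let $a$ satisfy the hypothesis, and let $\varepsilon>0$.

By Corollary 5.5, $V=V(\mathcal D/\mathcal N)$ has refinement, and there are projections $y,y'$ in matrices over the image of $A_\omega$ such that, modulo $\mathcal N$,
$$(a-\varepsilon)_+\precsim y\precsim a,\qquad(b_1-\tfrac12)_+\precsim y'\precsim b_1 .$$
The class of $y'$ is an order unit of $(V,\preceq)$.

Let $f$ be a state on $(V,\preceq)$, rescaled so that $f(p_e)=1$. Real rank zero makes
$$c\longmapsto\sup\{f(q):q\text{ a projection},\ q\precsim c\text{ modulo }\mathcal N\}$$
an invariant lower semicontinuous dimension function on $\bigcup_FM_\infty(D_F)$. By (Q3) and Section 2, it agrees on $M_\infty(A)$ with $d_\tau$ for some $\tau\in T(B)$. Thus $Kf(y)<f(y')$.

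By (Q3), Proposition 6.1 applies. We obtain
$$y=r+\sum_gz_g,\qquad\sum_g\alpha_gz_g\le y',\qquad4s^2n\,r\le n\sum_{g\in S}\alpha_gy',\quad s=|S|.$$

We transfer these relations to $D$. If $c\precsim c'$ modulo $\mathcal N$, then for every $\varepsilon'>0$ there are $x$ and a negligible $w\ge0$ with $c\le x^*c'x+w+\varepsilon'/4$. Hence, for most $i$,
$$[(c_i-\varepsilon')_+]\le[c_i']+o_i\quad\text{in }\mathrm{Cu}(D),\qquad\text{where }o_i\le_B[b_1].$$

Represent $r$ and the $z_g$ by subprojections of $y$, and lift them to positive contractions over $A_\omega$. Let $\bar r,\bar z_g$ be the Cuntz classes of the cut-downs by $\frac12$ of their $i$th coordinates. For most $i$,
$$[(a-2\varepsilon)_+]\le\bar r+\sum_g\bar z_g+o,\qquad\sum_g\alpha_g\bar z_g\le[b_1]+o',$$
$$4s^2n\,\bar r\le n\sum_{g\in S}\alpha_g[b_1]+o'',$$
where $o,o',o''\le_B[b_1]$. Lemma 4.1 in $I_{\{e\}}$ gives $\bar r\le_B2(m+1)^2[b_1]$. Therefore $(a-2\varepsilon)_+\precsim b$ for every $\varepsilon>0$. ∎

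## 7. A uniformly distributed central element

In this section $B$ need not be simple, and $T(B)\ne\emptyset$. The letter $\tau$ ranges over all *limit traces*, $(x_i)\mapsto\lim_\omega\tau_i(x_i)$ with $\tau_i\in T(B)$.

Let $\mathcal B\subset B_\omega$ be the graded algebra spanned by the $(B_g)_\omega$. Let $\mathcal M$ be its graded quotient by the closed span of the homogeneous $x$ with $\tau(x^*x)=0$ for all $\tau$. Let $\mathcal M^F$ be the corresponding quotient of $(D_F)_\omega$. It consists of the $F\times F$ matrices whose $(g,h)$ entry lies in $\mathcal M_{gh^{-1}}$.

We assume:

* **(H1)** Each $\mathcal M^F$ has real rank zero.
* **(H2)** There are elements $a\in A_+$, full in $B$, with $\sup_\tau d_\tau(a)$ arbitrarily small.

Both hold in the simple case. Indeed, (S) gives (H2) and shows that limit traces vanish on $\mathcal N$, so Corollary 5.5 gives (H1).

By *saturation* we mean the standard diagonal argument [KR, Lemma 3.1]. Countably many conditions on bounded homogeneous unknowns, expressed by uniform 2-norms or uniform trace values of polynomials, can be satisfied exactly if each finite subset can be satisfied approximately.

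**Proposition 7.1.** *There is a positive contraction $v\in\mathcal M_e$, commuting with the image of $B$, such that*
$$\tau(af(v))=\tau(a)\int_0^1f(t)\,dt\qquad(a\in A,\ f\in C[0,1],\ \text{all }\tau).$$

*Proof.* Say that a self-adjoint $x$ is *centred over* a unital subalgebra $P$ if it commutes with $P$ and $\tau(ax)=0$ for all $a\in P$ and all $\tau$. All subalgebras $P$ below are separable. A *symmetry* is a self-adjoint unitary.

**Step 1.** *For a projection $q\in\mathcal M^F$ and finitely many $w\in\mathcal M^F$, there is a symmetry $s\in q\mathcal M^Fq$ making all the $\sup_\tau|\tau(sw)|$ arbitrarily small.*

First take $w=1$. By (H1) and (H2), there is a projection $p$ of uniformly small trace with $[q]\le\sum_{i=1}^k\alpha_{g_i}[p]$ in $V(\overline{\bigcup_{F'}\mathcal M^{F'}})$. Write $[q]=\sum_i\alpha_{g_i}x_i$ with $x_i\le[p]$. A common refinement gives $[p]=\sum_{I\subset\{1,\dots,k\}}y_I$ with $x_i=\sum_{I\ni i}y_I$.

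Thus $q$ is an orthogonal sum of projections of classes $\alpha_{g_i}y_I$, $i\in I$. For each $I$, give these projections alternating signs. The resulting symmetry satisfies $|\tau(s)|\le\tau(p)$.

In general, assume that the $w$ are self-adjoint. Successive finite-spectrum approximations partition $q$ into projections $q_j$ such that every $q_jwq_j$ is close to a scalar multiple of $q_j$. Apply the first case to each $q_j$ and add the results.

**Step 2.** *Put $l=m_F$. For every $P\subset\mathcal M^F$ there is $x$ centred over $P$, with $\|x\|\le l+1$ and*
$$\tau(ax^2)\ge\tau(a)/(l+1)\qquad(a\in P_+).$$

It suffices to satisfy these conditions approximately for finitely many $a\in(D_F)_+$. Indeed, passing to a coordinate then gives approximate solutions in $D_F$, which we can use coordinatewise for a dense sequence in $P_+$.

Apply (Q1) to $D_F$. In the ultrapower, the completely positive maps $\phi^j\psi^j$ sum to a unital homomorphism. Arveson's Radon–Nikodym theorem gives
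$$\phi^j\psi^j(a)=\phi^j\psi^j(1)a=a\phi^j\psi^j(1).$$
On each matrix block, an order zero map has the form $y\mapsto\phi(e_{11})\otimes y$. By (H1), $\phi(e_{11})$ has finite-spectrum approximations in its hereditary subalgebra of $\mathcal M^F$.

We therefore obtain finite-dimensional subalgebras $L_0,\dots,L_l\subset\mathcal M^F$ and positive contractions $h_j\in L_j$ with the following properties, to any prescribed accuracy: $\sum_jh_j\approx1$, $h_ja\approx ah_j$, and $h_ja$ is close to $L_j$.

Apply Step 1 under a minimal projection of each block of $L_j$, and copy the result using matrix units. This gives a symmetry $s_j$ of $1_{L_j}\mathcal M^F1_{L_j}$ that commutes with $L_j$ and is almost orthogonal, in all traces, to any prescribed finite set. Choose $s_0,\dots,s_l$ successively so that $\tau(ah_js_j)$ and $\tau(ah_js_jh_{j'}s_{j'})$, $j\ne j'$, are uniformly small.

Then $x=\sum_jh_js_j$ almost commutes with each $a$, satisfies $\tau(ax)\approx0$, and has $\tau(ax^2)\approx\tau(a\sum_jh_j^2)$. Now use $\sum_jh_j^2\ge(\sum_jh_j)^2/(l+1)$.

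**Step 3. Normalisation.** Suppose that $\xi_1,\dots,\xi_L$ have norm at most $\eta\le\frac12$. Suppose that each $\xi_k$ is centred over an algebra $P_k$ containing $P,\xi_1,\dots,\xi_{k-1}$, and that $\tau(a\xi_k^2)\ge c\tau(a)$ for $a\in(P_k)_+$, where $c>0$. Put
$$\beta_k=(1-\xi_k^2)^{1/2},\qquad R_0=1,\quad R_k=\beta_1\cdots\beta_k,\qquad\zeta=\sum_{k=1}^LR_{k-1}\xi_k .\tag{7.1}$$

For $a\in P_+$ with $\tau(a)>0$, consider the state $\tau(a\,\cdot)/\tau(a)$ on the commutative algebra generated by the $\xi_k$. The summands of $\zeta$ are martingale differences bounded by $\eta$. Their squares sum to $1-R_L^2$, and $R_L^2$ has expectation at most $(1-c)^L$.

The martingale central limit theorem [Mc] says that the sums of a martingale difference array converge in law to $N(0,1)$ if the increments tend uniformly to zero and their squares sum to $1$ in probability in the limit. So the law of $\zeta$ tends to $N(0,1)$ as $\eta\to0$ and $(1-c)^L\to0$. This convergence is uniform in all the data, since a sequence of exceptions would itself be such an array.

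Use rescaled elements from Step 2, apply continuous odd approximations of the sign function to $\zeta$, and saturate. We obtain a symmetry in $\mathcal M^F$ centred over any given $P$.

**Step 4. Covariant symmetries.** Call a bounded self-adjoint family $s:G\to\mathcal M_e$ *covariant* if
$$b\,s(g)=s(hg)\,b\qquad(b\in B_h,\ g,h\in G).$$
Say that it is centred over $P$ if each of its values is.

Given $P\subset\mathcal M_e$, take a symmetry in $\mathcal M^F$ centred over the algebra generated by $D_F$ and all $P\otimes e_{g,g}$, $g\in F$. It is diagonal. Its entries are centred over $P$ and satisfy the covariance relation whenever $g,hg\in F$. Saturation as $F\uparrow G$ gives a covariant family of symmetries centred over $P$.

**Step 5.** *For $P\subset\mathcal M_e$ and $N\ge1$, there is a covariant family $y$, centred over $P$ and bounded by $\sqrt N$, such that for $a\in P_+$,*
$$\tau(ay(g)^2)=\tau(a),\qquad\tau(ay(g)y(g'))\ge-\tau(a)/N .\tag{7.2}$$

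List the binary words $\sigma$ of length less than $N$, with shorter words first. Successively choose covariant families of symmetries $s_\sigma$, each centred over the algebra generated by $P$ and all values of its predecessors. Define pointwise
$$q_\emptyset=1,\qquad q_{\sigma\pm}=q_\sigma(1\pm s_\sigma)/2,\qquad y=N^{-1/2}\sum_{|\sigma|<N}q_\sigma s_\sigma .$$

Put $\Pi_j=\sum_{|\sigma|=j}\tau(aq_\sigma(g)q_\sigma(g'))\ge0$. Terms involving two different words contribute nothing to $\tau(ay(g)y(g'))$, because the later symmetry is centred. Moreover,
$$\sum_\pm q_{\sigma\pm}(g)q_{\sigma\pm}(g')=\tfrac12q_\sigma(g)q_\sigma(g')\big(1+s_\sigma(g)s_\sigma(g')\big).$$
Therefore
$$N\tau(ay(g)y(g'))=\sum_{j<N}(2\Pi_{j+1}-\Pi_j)\ge-\Pi_0=-\tau(a).$$
If $g=g'$, every $\Pi_j$ equals $\tau(a)$. This proves (7.2).

**Step 6. Averaging.** Fix a finite set $S\subset G$ and $\varepsilon>0$. For small $\lambda>0$, the summable weight $w(t)=\exp(-\lambda|t|)$ satisfies $|w(h^{-1}t)-w(t)|\le\varepsilon w(t)$ for $h\in S$. Take $N\ge2\|w\|_1^2$ in Step 5, and define the covariant family
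$$\xi(g)=\sum_tw(t)y(gt).$$
By (7.2), $\tau(a\xi(g)^2)\ge\tau(a)/2$.

The numbers $\Gamma(t,t')=\tau(ay(t)y(t'))+\tau(a)/N$ are nonnegative. The coefficients $w(h^{-1}t)-w(t)$ of $\xi(h)-\xi(e)$ sum to zero. Hence, for $h\in S$ and $a\in P_+$,
$$\tau\big(a(\xi(h)-\xi(e))^2\big)\le\varepsilon^2\sum_{t,t'}w(t)w(t')\Gamma(t,t')\le2\varepsilon^2\tau(a\xi(e)^2).\tag{7.3}$$

Rescaling preserves the inequality between the two ends of (7.3). We may therefore choose families $\xi_1,\dots,\xi_L$ of this kind with norm at most any given $\eta\le\frac12$, each centred over the algebra generated by $A$ and all values of its predecessors. The constant $c>0$ of Step 3 is independent of $L$. Applying (7.1) pointwise gives a covariant family $\zeta$. We claim that
$$\|\zeta(h)-\zeta(e)\|_{2,\tau}^2\le8\varepsilon^2\qquad(h\in S).\tag{7.4}$$

Use unprimed symbols for values at $e$ and primed symbols for values at $h$. Put $a_k=R_{k-1}^{1/2}R_{k-1}'R_{k-1}^{1/2}$. Then $\tau_k=\tau(a_k\,\cdot)$ is a positive trace on $C^*(1,\xi_k,\xi_k')$. Expanding, and using $\xi_k^2+\beta_k^2=1$, gives
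$$\|R_{k-1}\xi_k-R_{k-1}'\xi_k'\|_2^2+\|R_k-R_k'\|_2^2=\|R_{k-1}-R_{k-1}'\|_2^2+\tau_k\big((\xi_k-\xi_k')^2+(\beta_k-\beta_k')^2\big).$$
The function $\sqrt{1-t^2}$ is 1-Lipschitz on $[-\frac12,\frac12]$, hence also 1-Lipschitz for tracial 2-norms. By (7.3), the last term is at most $4\varepsilon^2\tau_k(\xi_k^2)$. Furthermore,
$$\tau(a_k)-\tau(a_{k+1})=\tau_k(1-\beta_k\beta_k')\ge\tau_k\big(1-\tfrac12(\beta_k^2+\beta_k'^2)\big)\ge\tfrac12\tau_k(\xi_k^2).$$
So $\sum_k\tau_k(\xi_k^2)\le2$. The differences $R_{k-1}\xi_k-R_{k-1}'\xi_k'$ are mutually orthogonal in $L^2(\tau)$, and summing proves (7.4).

Let $\Phi$ be the standard normal distribution function, and put $v=\Phi(\zeta(e))$. Covariance and (7.4) give $\|[b,v]\|_{2,\tau}\le\sqrt8\,\varepsilon\|b\|$ for $b\in B_h$, $h\in S$. By Step 3, the law of $v$ is uniformly close to Lebesgue measure when $\eta$ is small and $L$ is large. Saturation finishes the proof. ∎

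We also need the following consequence for the trivial group.

**Corollary 7.2.** *Let $C$ be unital, have finite nuclear dimension, and contain a unital copy of $M_{2^\infty}$. Let $p$ be a nonzero projection in that copy. For every $n$ there are approximately central order zero maps $\psi:M_n\to C$ and contractions $x\in C$ with $\|1-\psi(1)-x^*px\|<\frac14$.*

*Proof.* We may assume that $C$ is separable [WZ, Proposition 2.6]. Suppose first that $T(C)\ne\emptyset$. Condition (H2) is clear. Since $C$ has no finite-dimensional representations, Lemma 5.1 with $y=0$ and (D) show that $\sup_\nu\nu(f_\kappa(a))\to0$ as $\kappa\to0$, for generic $a$. The proof of Corollary 5.5 then gives (H1).

Proposition 7.1 and saturation give uniform property Γ. By (Q6), there are approximately central $\psi$ for which $c=(1-\psi(1)-\frac1{16})_+$ has $\sup_\nu d_\nu(c)$ arbitrarily small. If $T(C)=\emptyset$, take $\psi=0$.

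Choose a nonzero projection $p'\in M_{2^\infty}$ with $(\dim_{\rm nuc}C+1)[p']\le[p]$, and arrange that $d_\nu(c)<\nu(p')$ for all $\nu$. By (Q3) and (Q2), $c\precsim p$. Hence $(1-\psi(1)-\frac18)_+=x^*px$ for a contraction $x=px$. ∎

## 8. Central matrices for one trace

We return to simple $B$. Fix $n$, a number $\varepsilon>0$, and a finite set $\mathcal F\subset B$ of homogeneous contractions.

Let $C$ be a graded algebra with a unital graded homomorphism $B\to C$. A *frame* in $C$ consists of an order zero map $\phi:M_n\to C$, a positive contraction $r\in M_k(C_e)$ and a contraction $x\in M_{k,1}(C)$, for some $k$, such that
$$\max_{b\in\mathcal F,\ \|y\|\le1}\|[\phi(y),b]\|<\varepsilon,\qquad\|1-\phi(1)-x^*rx\|<\tfrac14 .$$
We call $r$ the *remainder*. It is required to have degree $e$ so that Theorem 6.2 will apply.

**Lemma 8.1.** *Let $C\to C'$ be a graded surjection compatible with the maps from $B$. If $C'$ has a frame with remainder $r'$, then $C$ has a frame whose remainder maps to $r'\oplus0$.*

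*Proof.* Lift the data to an order zero map $\phi$, a positive contraction $r$ over $C_e$, and a contraction $x$. Let $z$ run through a quasicentral approximate unit of degree $e$ for the kernel. Consider
$$\phi_z=(1-z)^{1/2}\phi(\cdot)(1-z)^{1/2},\qquad r_z=r\oplus z^{1/j},\qquad x_z=\begin{pmatrix}x(1-z)^{1/2}\\z^{1/2}\end{pmatrix}.$$
For $c\in C$, the norm $\|(1-z)^{1/2}c(1-z)^{1/2}\|$ converges to the quotient norm of $c$. Thus both strict inequalities hold for suitable $z$ and large $j$. The maps $\phi_z$ are asymptotically order zero, so a small perturbation gives a frame. ∎

A frame in $\mathcal B\subset B_\omega$ gives frames in $B$ at most coordinates.

**Proposition 8.2.** *For every $\tau\in T(B)$ and $\delta>0$, there is a frame in $B$ with $\tau(r)<\delta$. Here $\tau$ is unnormalised on matrices.*

*Proof.* We may replace $\tau$ by $\tau\circ\mathbb E$. Put $N=\pi_\tau(B)''$, let $N_g$ be the weak closure of $B_g$, and let $Q$ be the norm-closed span of the $N_g$. Let $\mathcal Q\supset Q$ be the norm-closed span of the $(N_g)^\omega$ in the tracial ultrapower $N^\omega$. Kaplansky's theorem, applied to the algebras $D_F$, shows that $\mathcal B\to\mathcal Q$ is a graded surjection. By Lemma 8.1, it suffices to find the frame in $\mathcal Q$.

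The algebra $M=D''\subset N\bar\otimes B(\ell^2G)$ is injective and semifinite, with separable predual. Its type I and type II central projections are $\alpha$-invariant, so they commute with $B\otimes\mathcal K$. They therefore come from central projections of $N$ lying in $N_e$, and we can treat the two summands separately.

**Type II.** Here $M\cong M\bar\otimes\mathcal R$ by Connes' theorem. The homomorphisms in (Q7) asymptotically commute with $D$ and every $u_g$. Compressing by $p_e$ gives a unital homomorphism $M_n\to(N_e)^\omega\cap B'$. This is a frame with remainder zero.

**Type I.** Write $Z=L^\infty(X)$ for the centre of $M$, with its nonsingular $G$-action. Choose an abelian projection $q\in M$ of central support $1$, and identify $qMq$ with $Z$. Put $\mu(W)=\tau(q1_W)$.

Since $\alpha_g(q)\sim q$, we have $qMu_gq=Zt_g$ for unitaries $t_g$ in the corner cut out by $q$. They implement the action and satisfy $t_gt_h\in Zt_{gh}$. The measure $\mu$ is σ-finite and invariant. Let $Q_0$ be the norm-closed span of the $Zt_g$.

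Write $p_e=\sum_jv_jv_j^*$, with partial isometries $v_j\in M$ satisfying $v_j^*v_j=q1_{\{d\ge j\}}$. Here $d$ is the rank function of $p_e$, and $\int d\,d\mu\le1$. Then
$$v_i^*N_gv_j\subset Zt_g,\qquad v_iZt_gv_j^*\subset N_g .$$

*(a) Halving.* Suppose that a measurable set $U$ meets each orbit at most once. For nonzero $a\in A_+$, the central support $Y_a\subset X$ of $a$ meets almost every orbit, by fullness. Thus $\mu(U)\le\mu(Y_a)\le d_\tau(a)$, and (S) forces $\mu(U)=0$.

So every set of positive measure contains disjoint sets $U,gU$ of positive measure. By exhaustion, every set of finite measure is, apart from a subset of arbitrarily small measure, the union of two disjoint sets matched by finitely many group elements.

*(b) Matrices over a base.* Let $0<\mu(W)<\infty$, and suppose that every point of $W$ has the same stabiliser $H$. For $U\subset W$, put
$$T_U=\overline{\rm span}\{Z1_Ut_h:h\in H\}.$$
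We claim that for every $\delta'>0$ there are an order zero map $\psi:M_n\to1_WQ_01_W$, commuting as closely as desired with a given finite subset of $T_W$, a projection $p\in Z1_W$ and a contraction $x\in1_WQ_01_W$, such that
$$\mu(p)<\delta',\qquad\|1_W-\psi(1)-x^*px\|<\tfrac14 .\tag{8.1}$$

The algebra $Z1_W$ is central in $T_W$. So the unitaries $t_h1_W$, for $h$ in a finite generating set of $H$, generate a virtually nilpotent group $\Gamma$. Each $T_U$ is a quotient of $Z\otimes C^*(\Gamma)$, and $Z$ is an inductive limit of finite-dimensional algebras. By (Q5), the $T_U$ have uniformly bounded nuclear dimension.

Assume $\delta'<\mu(W)$ and put $W_0=W$. By (a), choose disjoint $W_j,W_j'\subset W_{j-1}$ omitting measure less than $4^{-j}\delta'$, and a partial isometry $w_j=\sum_gt_g1_{U_g}$, with finitely many terms, from $1_{W_j}$ to $1_{W_j'}$. A group element carrying a point of $W$ into $W$ normalises $H$. Hence $w_j^*T_{W_j'}w_j=T_{W_j}$.

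The $2^j$ partial isometries $w_1^{i_1}\cdots w_j^{i_j}1_{W_j}$, with $i_k\in\{0,1\}$, have orthogonal ranges. Together with $T_{W_j}$ they generate an algebra $C_j\cong M_{2^j}(T_{W_j})$. Its unit is $1_{Y_j}$ for a set $Y_j\subset W$ with $\mu(W\setminus Y_j)<\delta'/2$. Multiplication by $1_{Y_j}$ is a unital homomorphism $C_{j-1}\to C_j$, where $C_0=T_W$.

The limit $C=\varinjlim C_j$ has finite nuclear dimension and contains $M_{2^\infty}$ unitally. Apply Corollary 7.2 to the image of $1_{W_k}$, where $\mu(W_k)<\delta'/2$. By stability of order zero maps, the resulting strict inequalities can be realised in some $C_j$. The projection $1_{Y_j}$ commutes with $T_W$. Adding $1_{W\setminus Y_j}$ to both $p$ and $x$ gives (8.1).

*(c) Towers.* Use a word metric whose generators include the degrees of $\mathcal F$, and choose an integer $L>2/\varepsilon$. By [CFW], the orbit relation is, modulo null sets, an increasing union of finite equivalence relations. For one of these relations, let $\ell(\xi)$ be the largest integer $\rho\le L$ such that $S_\rho\xi$ lies in the class of $\xi\in X$. Put $\chi=\ell/L$.

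For each generator $g$, we have $|\chi(g\xi)-\chi(\xi)|\le1/L$. Both values vanish unless $\xi$ and $g\xi$ lie in the same class. Choosing the relation large enough gives
$$\int_{\{\chi<1\}}d\,d\mu<\delta/2 .$$

Partition $X$ into countably many towers $\bigsqcup_{g\in F}gW$ whose columns $F\xi$ are the classes. We can arrange that $\mu(W)<\infty$, that the stabiliser is constant on $W$, and that $d$ and $\chi$ are constant on each level. Set $\chi=0$ outside finitely many towers, keeping the preceding inequality. Regard $\chi$ as the element $\chi p_e$ of $N_e$.

On a tower, the partial isometries $v_jt_g1_W$, for $g\in F$ and $j\le d|_{gW}$, give a copy of $M_k(1_WQ_01_W)$ in $Q$. In this copy $\chi$ is a scalar diagonal matrix. For $b\in\mathcal F$, the element $b\chi$ connects only points in the same column. Hence $b\chi$ belongs to the direct sum, over the finitely many towers, of the algebras $M_k(T_W)$.

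Apply (b) to the matrix entries of these elements. Let $\Psi,p,x$ be the direct sums of the diagonal amplifications of the resulting data. We can arrange that $\tau(p)<\delta/2$ and $\|[\Psi(y),b\chi]\|<\varepsilon/2$ for contractions $y$. All these data commute with $\chi$.

Put $\phi=\chi\Psi$. Since $\|[\chi,b]\|\le1/L$ and
$$[\phi(y),b]=[\Psi(y),b\chi]+\Psi(y)[\chi,b],$$
the commutator condition holds. By (8.1), the remainder $p_e1_{\{\chi<1\}}\oplus p$ and the column with entries $(1-\chi)^{1/2}$ and $x\chi^{1/2}$ complete a frame. Its remainder has trace less than $\delta$. ∎

## 9. Proofs of the main results

*Proof of Theorem A.* Cut down by a nonzero projection of the unit fibre. The conclusions are invariant under stable isomorphism, so we may assume that $A$ is unital. If $A$ is finite-dimensional, use Lemma 3.1 and (Q8). Assume that it is infinite-dimensional.

We verify the criterion in (Q8). If $T(B)=\emptyset$, Theorem 6.2 shows that $\phi=0$ satisfies it. So assume $T(B)\ne\emptyset$.

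Fix $n,\mathcal F,\varepsilon$ and a nonzero $b\in B_+$. Choose $\delta>0$ such that $12\delta$ is a valid constant for $b$ in Theorem 6.2. By Proposition 8.2 and Hahn–Banach separation, there are finitely many frames $(\phi_i,r_i,x_i)$ in $B$ and positive weights $\lambda_i$ summing to $1$ such that
$$\sum_i\lambda_i\tau(r_i)<\delta\qquad(\tau\in T(B)).$$

Choose disjoint open intervals in $[0,1]$ of lengths $\lambda_i$. Choose continuous $[0,1]$-valued functions $g_i,g_i'$ supported in the $i$th interval, with $g_i'g_i=g_i$. Put $g_0=1-\sum_ig_i$. We can arrange that $g_0'g_0=g_0$ for a continuous $[0,1]$-valued function $g_0'$ of integral less than $\delta$.

Take $v$ from Proposition 7.1. In $\mathcal M$, put
$$\phi=\sum_ig_i(v)\phi_i,\qquad r=g_0'(v)\oplus\bigoplus_ig_i'(v)r_i,$$
and let $x$ be the column with entries $g_0(v)^{1/2}$ and $g_i(v)^{1/2}x_i$. The $g_i(v)$, $i\ge1$, are orthogonal and commute with $B$, so this is a frame. Every limit trace satisfies
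$$\tau(r)\le\delta+\sum_i\lambda_i\tau(r_i)<2\delta .$$

Lift this frame to $\mathcal B$ by Lemma 8.1 and pass to a coordinate. We obtain a frame $(\phi,r,x)$ in $B$ with $\sup_{\tau\in T(B)}\tau(r)<3\delta$. Then $d_\tau((r-\frac14)_+)<12\delta$ for all $\tau$, so
$$(1-\phi(1)-\tfrac12)_+\precsim(r-\tfrac14)_+\precsim b .$$

Let $f(t)=\min(2t,1)$. The order zero map $f(\phi)$ satisfies
$$1-f(\phi)(1)=2(1-\phi(1)-\tfrac12)_+\precsim b .$$
Also $f(\phi)(y)=h(\phi(1))\phi(y)$ for the fixed continuous function $h(t)=f(t)/t$. So the commutators of $f(\phi)$ with $\mathcal F$ tend to zero with $\varepsilon$. Homogeneous elements span a dense subspace of $B$, and (Q8) finishes the proof. ∎

*Proof of Corollary B.* In (1), use the canonical grading. In (2), use the spectral subspaces, noting that the dual group is finitely generated abelian. In (3), the gauge action has fixed-point algebra $\varinjlim\mathcal K(\mathcal H^{\otimes j})$, where $\mathcal H$ is the correspondence. Each term is a corner of a matrix algebra over $A$, so the limit has finite nuclear dimension. Theorem A applies in each case. ∎

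*Proof of Corollary C.* The gauge action grades $C^*(\Lambda,c)$ over $\mathbb Z^k$ with AF unit fibre, and the algebra satisfies the UCT [KPS1]. Theorem A gives (1).

A faithful graph trace induces a faithful densely defined trace, which implies stable finiteness [PSS]. Conversely, a tracial state on a vertex corner extends to a faithful densely defined trace, whose values on the vertex projections form a faithful graph trace. So if there is no faithful graph trace, a vertex corner is traceless. Its unit fibre is then infinite-dimensional: otherwise a minimal corner would be a twisted group algebra, which has a trace. Theorem 6.2 shows that the vertex corner is purely infinite. This proves (2).

Every cocycle on $\mathbb Z^k$ is cohomologous to the exponential of a real bilinear form [Ra, Example 3.1]. By [KPS2], the corresponding deformation has the same K-theory as $C^*(\Lambda)$, through an isomorphism preserving vertex classes. By (2), the simple deformations are UCT Kirchberg algebras. They are all unital if $\Lambda^0$ is finite, and all stable otherwise. The Kirchberg–Phillips theorem gives (3). ∎
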